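\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\Lsp}{\mathrm{Lsp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theor}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newenvironment{pf}{\par\noindent{\bf Proof.}}{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{Isospectral ellipsoids are congruent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

A compact Riemannian manifold, or a bounded Euclidean domain, comes with two sets of real numbers: the eigenvalues of its Laplacian and the lengths of its periodic trajectories. The wave trace connects them, and most of what is known about Kac's question \cite{Ka} rests on this connection. The spectrum does not determine the shape in general \cite{GWW}. Positive results usually assume that certain lengths are simple and certain orbits nondegenerate. Otherwise one cannot tell which orbit produces a given singularity of the wave trace, and contributions of different orbits may cancel.

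We prove, with no assumption of this kind, that the spectrum distinguishes any ellipsoid from all other ellipsoids. The smallest cases show where the difficulty begins. The heat invariants of a plane domain give its area and perimeter, and these determine an ellipse. For a convex body in $\R^3$ they give the volume, the area and the mean width, and these determine an ellipsoid by a theorem of Petrov and Tarasov \cite{PT}. In higher dimensions, and for the closed hypersurfaces, the heat invariants are hyperelliptic integrals in the axes, and there is no evident way to invert them.

\begin{theor}\label{t1}
Two ellipsoidal hypersurfaces of dimension at least two with the same Laplace--Beltrami spectrum are congruent.
\end{theor}

\begin{theor}\label{t2}
Two solid ellipsoids of any dimension with the same Dirichlet spectrum, or with the same Neumann spectrum, are congruent.
\end{theor}

Eigenvalues are counted with multiplicity, and the ellipsoids may have repeated axes. For lengths we need neither multiplicities nor a marking. A single trajectory sees at most two copies of a repeated axis, so we define the \emph{reduced axes} of an ellipsoid to be the list of its semi-axes, with every value that occurs more than twice listed exactly twice.

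\begin{theor}\label{t3}
For two ellipsoidal hypersurfaces of dimension at least two the following are equivalent.
\begin{enumerate}
\item They have the same set of lengths of closed geodesics.
\item The solids they bound have the same set of lengths of periodic billiard trajectories.
\item They have the same reduced axes.
\end{enumerate}
\end{theor}

In particular, two ellipsoids with distinct axes are congruent as soon as their geodesic flows are conjugate by a time preserving bijection.

The closest earlier results concern larger classes of shapes under genericity hypotheses. Zelditch \cite{Ze} recovers analytic convex surfaces of revolution that satisfy simplicity and nondegeneracy conditions on their closed geodesics. Hezari and Zelditch \cite{HZ1} recover analytic domains with the symmetries of an ellipsoid, under conditions of the same kind on a bouncing ball orbit. In the plane they prove that ellipses are infinitesimally rigid among symmetric domains \cite{HZ2}, and that ellipses of small eccentricity are determined among all smooth domains \cite{HZ3}. The geodesic flows of two-dimensional ellipsoids are compared up to orbital equivalence in \cite{BF}. To our knowledge, Theorem \ref{t1} is new already for surfaces in $\R^3$, and Theorem \ref{t2} is new from $\R^4$ on. We do not address the harder question of recognizing an ellipsoid among all domains or all metrics.

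Our proof uses many long orbits at once. Most closed geodesics fill invariant tori, and their lengths are the values $h(m)$ of a transcendental homogeneous function at lattice points. If two ellipsoids share their lengths, the equation $h(m)=h'(m')$ has very many integer solutions. The counting theorem of Pila and Wilkie \cite{PW} then forces an identity $h=h'\circ A$, and hence a linear relation between the action variables. The actions are periods of hyperelliptic spectral curves. An Ax--Schanuel inequality shows that the relation comes from an algebraic correspondence between the two families of curves, and the singular members of the families give back the axes. Applied to one ellipsoid, the same argument shows that almost every length $h(m)$ belongs to a single family of geodesics. This excludes cancellation in the wave trace.

The combination of counting with functional transcendence is the method of Pila and Zannier \cite{PZ}. Unlikely intersections were applied to other questions on elliptic billiards by Corvaja and Zannier \cite{CZ}. The technique of recovering the underlying data from the locus of singular spectral curves is used by Kouvidakis and Pantev \cite{KP} for the Hitchin system.

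Section 1 describes the closed geodesics, including those on singular levels of the integrals. Section 2 computes the monodromy of the spectral curves and derives the properties of $h$. Section 3 classifies the linear relations between the actions of two ellipsoids, and Section 4 contains the counting argument. Hypersurfaces are treated in Section 5 and solids in Section 6. The Appendix proves the form of the Ax--Schanuel inequality that we use.

\bigskip
\noindent{\bf Notation and Conventions}
\medskip

\noindent
$x=(x_0,\dots,x_r)$: a point of $\R^{n_0}\oplus\dots\oplus\R^{n_r}$, where $\sum n_i\ge3$.\\
$E$: the ellipsoid $\sum|x_i|^2/a_i=1$, with $0<a_0<\dots<a_r$. It bounds the solid $\Omega$.\\
$\eps_i=\min(n_i,2)$. We call $a_i$ \emph{simple} if $\eps_i=1$ and \emph{multiple} if $\eps_i=2$.\\
$q$: the number of multiple $a_i$.\\
$k=r+q$ and $d=2r+q$. Thus $k=1$ exactly when $E$ is a sphere.\\
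$\Lsp(E)$: the set of lengths of closed geodesics, iterates included.\\
\emph{Definable} means definable in the o-minimal structure $\R_{\rm an,exp}$.\\
A prime always refers to a second ellipsoid $E'$, never to a derivative.

\section{Closed geodesics}

\subsection{Separation of variables}

We recall Jacobi's integration in the form given by Moser \cite{Mo}; for repeated axes compare \cite{DDB}. For a point $x$ and a velocity $y$ put
\[
U=\sum_i\frac{|x_i|^2}{a_i-\lambda}-1,\qquad
V=\sum_i\frac{x_i\cdot y_i}{a_i-\lambda},\qquad
W=\sum_i\frac{|y_i|^2}{a_i-\lambda},\qquad \Phi=V^2-UW .
\]
By the theorem of Chasles, the rational function $\Phi(\lambda)$ is constant along geodesics of $E$ and along billiard trajectories in $\Omega$. So are the angular momenta $x_i\wedge y_i$, whose norms we denote by $J_i$. The function $\Phi$ belongs to
\[
\widehat\fB=\Big\{R(\lambda)\Big/\prod(\lambda-a_i)^{\eps_i}\ :\ \deg R\le k\Big\}.
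\]
If $y$ is tangent to $E$ at $x$, then $\Phi$ lies in the $k$-dimensional subspace $\fB$ of functions vanishing at $0$. Define linear forms $e$ and $\rho_i$ on $\widehat\fB$ by the expansions $\Psi=-e(\Psi)/\lambda+\cdots$ at $\infty$ and $\Psi=-\rho_i(\Psi)/(\lambda-a_i)^2+\cdots$ at $a_i$. Then $e(\Phi)=|y|^2$ and $\rho_i(\Phi)=J_i^2$. For a unit speed geodesic we can therefore write
\begin{equation}\label{phi}
\Phi=\Phi_s=-\lambda\prod_{l=1}^{k-1}(\lambda-s_l)\Big/\prod_{i=0}^r(\lambda-a_i)^{\eps_i}.
\end{equation}

Suppose that $x\in E$ and no $x_i$ vanishes. Then $U_\lambda>0$, and the zeros of $U$ are $\lambda_0=0$ and one point $\lambda_j$ in each interval $(a_{j-1},a_j)$. Since $\dot U=2V$, we have
\begin{equation}\label{speed}
V(\lambda_j)^2=\Phi(\lambda_j),\qquad |\dot\lambda_j|=2\sqrt{\Phi(\lambda_j)}\big/U_\lambda(\lambda_j).
\end{equation}
For $\Psi\in\widehat\fB$, the residue theorem applied to $\Psi/U$ gives
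\begin{equation}\label{res}
\sum_{j}\frac{\Psi(\lambda_j)}{U_\lambda(\lambda_j)}+\sum_i\frac{\rho_i(\Psi)}{|x_i|^2}=e(\Psi).
\end{equation}
The term $j=0$ vanishes when $\Psi\in\fB$. If some $x_i$ are zero, the same formulas hold for the smaller ellipsoid obtained by omitting them, provided $\Psi$ has no pole at the omitted $a_i$.

\subsection{The regular levels}

We identify tangent and cotangent vectors. A value $\Phi$ taken at a nonzero vector of $T^*E$ is \emph{regular} if the $s_l$ are distinct from each other, from $0$ and from the $a_i$. The set of vectors at which this value is taken is its \emph{level}.

A regular $\Phi$ has a pole at each $a_i$, so no $x_i$ vanishes identically along a geodesic on its level. By (\ref{speed}), $\Phi$ is positive somewhere in each $(a_{j-1},a_j)$. It changes sign at most $2r+1$ times, and it does so at $0$ and at each simple $a_i$. It is positive near $-\infty$ and negative near each multiple $a_i$. Hence $\{\Phi>0\}$ consists of $(-\infty,0)$ and exactly one interval $\beta_j\subset(a_{j-1},a_j)$ for each $j=1,\dots,r$. We call these intervals \emph{bands}. Each simple $a_i$ is an end of exactly one band.

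Let $I(\Phi)\in\R^k$ be the vector of \emph{actions}
\[
\int_{\beta_j}\sqrt\Phi\,d\lambda\quad(1\le j\le r),\qquad 2\pi J_i\quad(a_i\text{ multiple}).
\]
Let $L\subset\Z^k$ be the lattice of vectors whose $j$-th entry is even whenever $\beta_j$ ends at some $a_i$.

\begin{lem}\label{regular}
Regular values exist. Near any one of them:
\begin{enumerate}
\item $I$ is a system of coordinates on $\fB$;
\item the Hamiltonian flows of the components of $I$ define a free action of $\R^k/L$;
\item the isometries of $E$ permute the components of each level transitively;
\item the image of Liouville measure under $I$ is a constant times $\prod J_i^{n_i-2}\,dI$, the product being over the multiple $a_i$.
\end{enumerate}
\end{lem}

\begin{pf}
If $dI(\Psi)=0$, then $\Psi$ has no double pole and has a zero in each band. So $\Psi=\lambda R/\prod(\lambda-a_i)$, where $R$ has degree at most $r-1$ and has $r$ zeros. This proves (1).

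Where no $x_i$ vanishes, the $\lambda_j$ and the $x_i/|x_i|$ identify $E$ with $\prod(a_{j-1},a_j)\times\prod S^{n_i-1}$. Since $|x_i|^2$ is a constant times $\prod_j(a_i-\lambda_j)$, the momentum conjugate to $\lambda_j$ is $p_j=-V(\lambda_j)/2$. The covector $\eta_i$ on the $i$-th sphere has length $J_i$. A level is thus given by the $k$ equations
\begin{equation}\label{stackel}
4p_j^2=\Phi(\lambda_j),\qquad |\eta_i|^2=\rho_i(\Phi).
\end{equation}
Read as linear equations for $\Phi\in\fB$, they have a unique solution, by the count just made. So the values of $\Phi$ fill an open set, and regular ones exist. At a point of a regular level where a simple $x_i$ vanishes, exactly one $\lambda_j$ equals $a_i$. There we put $\lambda_j=a_i\pm z^2$. This gives smooth coordinates, the $j$-th equation becomes $p_z^2=z^2\Phi(a_i\pm z^2)$, and the linear system is still invertible.

For fixed regular $\Phi$ the equations (\ref{stackel}) have nonzero differentials and involve disjoint sets of canonical variables. Hence $\Phi$ is a submersion with coisotropic fibres. The characteristic leaves are products of circles of two kinds. A circle of the first kind covers the oval $4p_j^2=\Phi(\lambda_j)$ over $\beta_j$. It covers it twice if $\beta_j$ ends at some $a_i$, because $x_i$ changes sign there, and once otherwise. A circle of the second kind is a great circle of a sphere. The integrals of $y\cdot dx$ over these circles are the components of $I$, doubled as prescribed by $L$. The action--angle theorem \cite{Ne} gives (2).

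The quotient of a level by $\prod O(n_i)$ is a product of ovals and is connected, which gives (3). For (4), note that $T^*S^{n_i-1}$ contributes a constant times $J_i^{n_i-2}dJ_i$. For fixed $J$, the variables $(\lambda_j,p_j)$ contribute a constant times Lebesgue measure in the remaining actions.
\end{pf}

The speed $|y|$ is therefore a function $H(I)$, homogeneous of degree one. The geodesic flow at time $t$ is the action of $t\nu$, where $\nu=\nabla H$. In the parameters (\ref{phi}) the frequency vector $\nu$ is characterized by
\begin{equation}\label{nu}
\nu\cdot I=1,\qquad \nu\cdot\partial_lI=0\quad(\partial_l=\partial/\partial s_l).
\end{equation}
The geodesics on a level have period $\ell$ exactly when $m=\ell\nu$ lies in $L$, and then $\ell=m\cdot I$.

\subsection{Arbitrary levels}

\begin{lem}\label{closed}
There are a constant $C$ and finitely many semialgebraic manifolds $\cS\subset\{\Phi\in\fB:e(\Phi)=1\}$, each with a definable $C^1$ map $I_\cS:\cS\to\R^k$, having the following property. For every closed geodesic, of length $\ell$ and with integral $\Phi$, there are an $\cS\ni\Phi$ and an $m\in\Z^k$ with $|m|\le C\ell$ such that $\Phi$ is a critical point of $m\cdot I_\cS$ with critical value $\ell$.

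If $\dim\cS=k-1$, then on $\cS$ the $s_l$ are distinct from each other, from $0$ and from the $a_i$, and each component of $I_\cS$ is a constant multiple of a period of $\sqrt\Phi\,d\lambda$.
\end{lem}

\begin{pf}
Stratify the real functions (\ref{phi}) by the multiplicities of the $s_l$, and by the order and coincidences of the real $s_l$ with $0$ and the $a_i$. A tangent vector $\Psi$ to the stratum of $\Phi$ has $e(\Psi)=0$ and vanishes at every multiple zero of $\Phi$. Its order at each $a_i$ is at least that of $\Phi$.

Given a closed geodesic, omit the $x_i$ that vanish identically on it. Neither $\Phi$ nor $\Psi$ has a pole at the omitted $a_i$. The other $x_i$ vanish only at finitely many times, so (\ref{speed}) and (\ref{res}) apply. Each $\lambda_j$ with $j\ge1$ is a continuous periodic function with values between two consecutive remaining $a_i$.

Suppose that $\lambda_j$ is a constant $z$. Then $U(z)$ and $V(z)$ vanish at all times. The geodesic equation $\dot y_i=-\sigma x_i/a_i$ gives $\dot V=W-\sigma U/\lambda$, so $W(z)=0$ as well. Hence $z$ is a multiple zero of $\Phi$, and $\Psi(z)=0$.

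Suppose that $\lambda_j$ is not constant. By (\ref{speed}) it cannot reach a multiple zero of $\Phi$ inside its interval, it cannot cross a simple zero, and it cannot turn at an interior point where $\Phi>0$. So it runs back and forth, say $m_j$ times, over an interval on which $\Phi>0$ and whose ends are zeros of $\Phi$ or points $a_i$.

Finally, if $J_i\ne0$, then $x_i$ turns in a fixed plane with angular velocity $J_i/|x_i|^2$, and makes a whole number of turns.

Take as components of $I_\cS$ the integrals of $\sqrt\Phi$ over these intervals and the nonzero $2\pi J_i$, completed by zeros to $k$ entries. Let $m$ list the numbers of oscillations and of turns. There are finitely many choices of stratum and intervals, and we list a stratum once for each choice. The maps $I_\cS$ are definable, because integrals of semialgebraic families of functions are \cite{CLR}.

Integrate (\ref{res}) over the geodesic, using (\ref{speed}). Taking $\Psi=\Phi$ gives $m\cdot I_\cS=\ell$. Taking $\Psi$ tangent to $\cS$ gives $2m\cdot dI_\cS(\Psi)=0$.

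The flow up to time one is definable. So in unit time the number of oscillations of $\lambda_j$, and the number of isolated zeros of any linear function of $x_i$, are uniformly bounded. Thus $|m|\le C\ell$. The last assertion is clear from the construction.
\end{pf}

\section{Spectral curves}

In Sections 2 and 3 we assume $k\ge2$, so that $r\ge1$.

\subsection{Periods and monodromy}

Let $B\subset\C^{k-1}$ be the set where the $s_l$ are distinct from each other, from $0$ and from the $a_i$. For $s\in B$ the \emph{spectral curve} $\mu^2=\Phi_s(\lambda)$ has genus $r$. It is branched over $0$, $\infty$, the $s_l$ and the simple $a_i$. Remove the points over the multiple $a_i$, and let $\cV$ be the anti-invariant part of the first complex homology of what remains. It has dimension $d$. The radical $\cR$ of its intersection form $\langle\ ,\ \rangle$ has a basis of $q$ \emph{residue cycles}, one for each multiple $a_i$.

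The form $\omega=\mu\,d\lambda$ has no residue over $\infty$, so integration defines $v(s)\in\cV^*$. We write $u_c(s)=v(s)(c)$ for the period over $c\in\cV$. The square of the residue over $a_i$ is a constant times $\prod_l(s_l-a_i)$. Since $q\le k-1$, Cauchy's determinant shows that
\begin{equation}\label{cauchy}
\text{the $q$ residues have independent differentials everywhere on $B$.}
\end{equation}

\begin{lem}\label{exact}
Let $R(\lambda)$ be a rational function that vanishes at $\infty$ and has at most $d$ poles counted with multiplicity, all among the $s_l$. If all periods of $R\omega$ vanish, then $R=0$.
\end{lem}

\begin{pf}
We have $R\omega=d(g\mu)$ with $g$ a rational function of $\lambda$. Comparing orders shows that $g$ vanishes at $0$ and at every $a_i$, and is finite at $\infty$. If $R$ has a pole of order $N_l\ge0$ at $s_l$, then $g$ has order at least $1-N_l$ there. The orders of $g$ thus add up to at least $(r+2)+(k-1)-\sum N_l\ge1$. So $g=0$.
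\end{pf}

The derivative $\partial_l^j\omega$ is a nonzero multiple of $\omega/(\lambda-s_l)^j$. Hence $\partial_1v,\dots,\partial_1^dv$ is a basis of $\cV^*$. In particular the periods over a basis of $\cV$, together with the constant $1$, are linearly independent as functions of $s_1$.

Let $G$ be the identity component of the Zariski closure of the monodromy of $\cV$ over $B$.

\begin{lem}\label{group}
$G$ consists of all automorphisms of $\cV$ that preserve $\langle\ ,\ \rangle$ and fix $\cR$ pointwise. Thus $G\cong\Sp(\cV/\cR)\ltimes\Hom(\cV/\cR,\cR)$.
\end{lem}

\begin{pf}
Monodromy acts on the residue cycles by signs, so $G$ lies in this group. An arc from $s_1$ to another finite branch point lifts to a cycle $\delta\notin\cR$. By the Picard--Lefschetz formula, the Lie algebra of $G$ contains $c\mapsto\langle c,\delta\rangle\delta$. Disjoint arcs to the $2r$ other finite branch points give a basis $\delta_i$ of $\cV/\cR$ with $\langle\delta_i,\delta_j\rangle\ne0$ for $i\ne j$. In $\mathfrak{sp}=\mathrm{Sym}^2$, the $\delta_i^2$ and their brackets span everything. So $G$ maps onto $\Sp(\cV/\cR)$.

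The kernel is stable under $\Sp$, so it equals $\Hom(\cV/\cR,\cR_0)$ for a subspace $\cR_0\subset\cR$. If $\cR_0\ne\cR$, then $\cV/\cR_0$ is semisimple, and there is a $G$-invariant functional that is nonzero on $\cR$. Such a functional kills every $\delta$. But two arcs passing on opposite sides of a multiple $a_i$ give cycles that differ by the residue cycle at $a_i$. This is a contradiction.
\end{pf}

\begin{lem}\label{infinite}
Let $T\subset B$ be an irreducible algebraic curve through a point where the ratios $a_i/s_l$ are all distinct. Then the monodromy of $\cV$ along $T$ is infinite.
\end{lem}

\begin{pf}
Suppose it is finite. On a finite cover of $T$ the period matrix of the spectral curve is then a holomorphic map to a bounded domain, hence constant. By Torelli's theorem the branch points move by M\"obius transformations, and these fix $0$ and $\infty$. So there is no simple $a_i$, we have $k-1=2r\ge2$, and $T$ is an orbit $s=\tau\sigma$ with $\tau\in\C^*$.

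In the coordinate $\lambda/\tau$ the curve is fixed and the punctures lie over the points $a_i/\tau$. Let $\tau$ run closely around an arc from $a_0/\sigma_1$ to $a_0/\sigma_2$ that avoids $0$ and the other $a_i/\sigma_l$. The two punctures over $a_0/\tau$ travel along cycles $\pm\delta$ that are nonzero in the homology of the compact curve. The other punctures travel along contractible loops. The monodromy adds to $c$ a nonzero multiple of $\langle c,\delta\rangle$ times the residue cycle at $a_0$. It has infinite order.
\end{pf}

\subsection{The length function}

Fix a regular value of $\Phi$ of unit speed. Nearby, the actions are the periods over a basis of a $k$-dimensional subspace $\Lambda\subset\cV$. This subspace contains $\cR$, and $\Lambda/\cR$ is Lagrangian. We regard $\nu$ as a vector of $\Lambda$, and $I$ as $v|_\Lambda$.

We shall use the following remark. A polynomial identity among periods and their derivatives persists under analytic continuation. It therefore persists when all the cycles are moved by an element of $G$.

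\begin{prop}\label{h}
\begin{enumerate}
\item For general $s$ the matrix $(\nu\cdot\partial_l\partial_jI)$ is invertible.
\item The points $(I(s),\nu(s))$ are Zariski dense in the quadric $I\cdot\nu=1$.
\end{enumerate}
\end{prop}

\begin{pf}
(1) For $l\ne j$, partial fractions express $\partial_l\partial_j\omega$ through $\partial_l\omega$ and $\partial_j\omega$. So the matrix is diagonal, by (\ref{nu}). Let $M\subset\cV^*$ be spanned by $\partial_1v,\dots,\partial_{k-1}v$ and $\partial_l^2v$. It has dimension $k$ by Lemma \ref{exact}, and $M_0=M\cap\cR^\perp$ has dimension $r$ by (\ref{cauchy}).

If the $l$-th diagonal entry vanishes identically, the pairing of $M$ with $\Lambda$ is degenerate. So is its pairing with $\gamma\Lambda$ for every $\gamma\in G$. Then $M_0$ meets every Lagrangian subspace of $\cR^\perp$ nontrivially. But every subspace of half dimension has a Lagrangian complement. Indeed, write $M_0=N\oplus M_1$ and $M_0^\perp=N\oplus M_2$ with $N$ their common radical, and add the graph of an anti-symplectic isomorphism $M_1\to M_2$ to a Lagrangian complement of $N$ in $(M_1\oplus M_2)^\perp$.

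(2) For $\gamma\in G$ near $1$ put $I^\gamma=v\circ\gamma|_\Lambda$, and define $\nu^\gamma$ by (\ref{nu}). By the remark, it is enough to show that $(s,\gamma)\mapsto(I^\gamma,\nu^\gamma)$ has rank $2k-1$ at $(s,1)$. We use three kinds of variation.

Varying $s$ moves $I|_\cR$ with rank $q$, while $G$ fixes $I|_\cR$. Next, $\nu\notin\cR$ by (\ref{cauchy}). The stabilizer of $\Lambda$ in $G$ is transitive on $\Lambda\setminus\cR$, and for $\gamma$ in it $\nu^\gamma=\gamma^{-1}\nu$. This contributes $k$. Finally, the transvections $c\mapsto c+t\langle c,\delta\rangle\delta$ with $\langle\nu,\delta\rangle=0$ leave $\nu^\gamma=\nu$ and change $I$ by $t\,v(\delta)\langle\,\cdot\,,\delta\rangle$. Since $v(\nu)=1$, a general such $\delta$ has $v(\delta)\ne0$. So these changes span the annihilator of $\cR+\C\nu$ in $\Lambda^*$, of dimension $r-1$. The total is $q+k+r-1=2k-1$.
\end{pf}

By (1) we can fix a small round open cone $\cC\subset\R^k$ such that each $\xi$ in a conical neighbourhood of its closure is a positive multiple of $\nu(s(\xi))$, with $s(\xi)$ analytic. Put
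\[
\Phi_\xi=\Phi_{s(\xi)},\qquad h(\xi)=\xi\cdot I(\Phi_\xi).
\]
The function $h$ is definable on $\cC$ and homogeneous of degree one. By (\ref{nu}) we have $\nabla h(\xi)=I(\Phi_\xi)$, and this map has rank $k-1$. For $m\in L\cap\cC$, all geodesics on the level $\Phi_m$ have period $h(m)$. Part (2) says that
\begin{equation}\label{dense}
\text{the graph of $\nabla h$ over any open subset of $\cC$ is Zariski dense in $\C^{2k}$.}
\end{equation}

\section{Correspondences between two families of spectral curves}

We say that $(E',\Phi_{s'})$ is a \emph{rescaling} of $(E,\Phi_s)$ by $\kappa>0$ if $r'=r$, $a_i'=\kappa a_i$, $\eps_i'=\eps_i$, and $s'=\kappa s$ up to order. This section proves the following statement.

\begin{prop}\label{torelli}
Let $k'=k\ge2$, and let $\psi$ be a biholomorphism between small connected open subsets of $B$ and $B'$. Suppose there is a linear map $A:\Lambda\to\cV'$ with
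\begin{equation}\label{rel}
u_c=u'_{Ac}\circ\psi\qquad\text{for all }c\in\Lambda .
\end{equation}
Then $(E',\Phi_{\psi(s)})$ is a rescaling of $(E,\Phi_s)$.
\end{prop}

\subsection{The map $\psi$ is algebraic}

\begin{lem}\label{algebraic}
The map $\psi$ is algebraic, and $\psi^*$ identifies the space of all periods of $\omega'$ with the space of all periods of $\omega$.
\end{lem}

\begin{pf}
Let $Y\subset B\times B'$ be the Zariski closure of the graph $\Gamma$ of $\psi$. Replace $Y$ by a finite \'etale cover of a smooth open subset, and shrink and lift $\Gamma$. We may then assume that the Zariski closure $G_Y$ of the monodromy of $\cV\oplus\cV'$ over $Y$ is connected. Since $Y$ dominates $B$ and $B'$, the group $G_Y$ maps onto $G$ and $G'$. Its image in the product of the two symplectic groups is therefore semisimple, and its radical is unipotent.

Assume that $\dim Y>k-1$. The fibres of $Y\to B$ then have positive dimension. By Lemma \ref{infinite}, the identity component $K$ of the kernel of $G_Y\to G$ is a nontrivial normal subgroup of $G'$. By Lemma \ref{group}, either $K=G'$, or $K=\Hom(\cV'/\cR',\cR_0)$ with $0\ne\cR_0\subset\cR'$. At a general point of $Y$ the functional $v'$ is nonzero, and in the second case it is nonzero on $\cR_0$, by (\ref{cauchy}). In both cases the $K$-orbit of $v'$ is open in $v'+\cR'^\perp$. Similarly the $G$-orbit of $v$ is open in $v+\cR^\perp$. Hence the $G_Y$-orbit of $(v,v')$ is open in the affine space
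\[
(v+\cR^\perp)\times(v'+\cR'^\perp).
\]

Let $p=\dim(\cR\cap A^{-1}\cR')$. On this affine space the linear equations $v(c)=v'(Ac)$, for $c\in\Lambda$, have rank $k-p$. Let $X$ be the Zariski closure of the graph over $\Gamma$ of the full period matrix of $\cV\oplus\cV'$. Its general fibre over $Y$ lies in a $G_Y$-torsor and satisfies these equations. The Gauss--Manin connection has regular singularities, so Proposition \ref{ax} applies and gives
\[
k-1+\dim G_Y\ \le\ \dim X\ \le\ \dim Y+\dim G_Y-(k-p).
\]
Thus $\dim Y\ge2k-1-p$. On the other hand, the equations (\ref{rel}) with $c\in\cR\cap A^{-1}\cR'$ involve only residues. They are algebraic, so they hold on $Y$, and their differentials are independent by (\ref{cauchy}). Thus $\dim Y\le2k-2-p$, a contradiction.

So $\dim Y=k-1$ and $\psi$ is algebraic. Continuing (\ref{rel}) along $Y$ gives $u_{\gamma c}=u'_{\gamma'Ac}\circ\psi$ for all $(\gamma,\gamma')\in G_Y$. The $G$-orbit of any vector outside $\cR$ spans $\cV$, so every period of $\omega$ is a pull-back. This forces $A\Lambda\not\subset\cR'$, because $d>k>q'$. The same argument then gives the opposite inclusion.
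\end{pf}

In particular $d=d'$. As $k=k'$, it follows that $r=r'$ and $q=q'$.

\subsection{The discriminant and the axes}

\begin{lem}\label{web}
After renumbering the $s'_l$, we have $s_l'=\psi_l(s_l)$ for each $l$.
\end{lem}

\begin{pf}
We may assume $k\ge3$. By Lemma \ref{exact} the map $v$ is an immersion into $\cV^*$. By Lemma \ref{algebraic}, $v$ and $v'\circ\psi$ differ by a linear isomorphism. So they have the same second fundamental form $\mathrm{II}$, with values in $\cV^*$ modulo the tangent space. We saw that $\mathrm{II}(\partial_l,\partial_j)=0$ for $l\ne j$. Since $k+1\le d$, Lemma \ref{exact} shows that any two of the vectors $\mathrm{II}(\partial_l,\partial_l)$ are independent. Therefore $\mathrm{II}(\zeta,\cdot)$ has rank one exactly when $\zeta$ is a coordinate direction, and $d\psi$ permutes these directions.
\end{pf}

\noindent{\bf Proof of Proposition \ref{torelli}.}
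Fix $s_2,\dots,s_{k-1}$, and write $t=s_1$ and $t'=\psi_1(t)$. Let $b_1,\dots,b_d$ be the points $0,a_0,\dots,a_r,s_2,\dots,s_{k-1}$ at which the $t$-line leaves $B$. Then
\[
\Phi=-(\lambda-t)\chi^2,\qquad \chi=\prod(\lambda-b_j)^{e_j/2},\qquad e_j\in\{1,-1,-2\},\qquad \sum e_j=-2 .
\]
Put $P=\prod(\lambda-b_j)$, and let $u$ be a period of $(\lambda-t)^\alpha\chi\,d\lambda$, where $\alpha=\pm\frac12$. The periods of the differential of $P\chi\,(\lambda-t)^{\alpha-d+1}$ vanish. Expanding it in powers of $\lambda-t$ gives the Jordan--Pochhammer equation
\[
\partial_t^du=\Big(\sum_j\frac{\alpha+e_j/2+2-d}{t-b_j}\Big)\partial_t^{d-1}u+\text{lower order terms}.
\]
The Wronskian of a basis of periods is therefore a constant times
\[
w_\alpha=\prod(t-b_j)^{\alpha+e_j/2+2-d},
\]
and the constant is nonzero by the remark after Lemma \ref{exact}.

Up to constants, $w_{1/2}$ is the Wronskian of the $d$ periods of $\omega$, and $w_{-1/2}$ is the Wronskian of these periods together with $1$. They transform as differentials of weights $d(d-1)/2$ and $d(d+1)/2$. By Lemma \ref{algebraic}, the differential and the function
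\[
\eta=\frac{(dt)^d}{\prod(t-b_j)},\qquad F=\prod(t-b_j)^{e_j+4-d}
\]
agree with $\psi_1^*\eta'$ and $\psi_1^*F'$ up to constant factors. The degree of $F$ is $-2+4d-d^2$, which is not zero.

Take a compact curve on which both $t$ and $t'$ are meromorphic. At a point where $t$ has local degree $N$, the pair $(d+\mathrm{ord}\,\eta,\ \mathrm{ord}\,F)$ equals $N$ times
\[
(0,-\deg F)\ \text{ over }\infty,\qquad (d-1,\ e_j+4-d)\ \text{ over }b_j,\qquad (d,0)\ \text{ elsewhere}.
\]
The same table holds for $t'$. Since $d\ge3$, different vectors of the table can be proportional only when $(d,e_j)$ is $(3,-1)$ or $(5,1)$. So if $d\ne3,5$, the functions $t$ and $t'$ have the same poles and the same local degree everywhere, and $dt'/dt$ is constant. If $d=3$ or $5$, then $q=1$, because $d=2r+q$ and $q\le r+1$. Let $a$ and $a'$ be the unique multiple values for $E$ and $E'$. The table shows that $t-a$ and $t'-a'$ have the same divisor.

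In all cases $t'=\kappa t+\beta$ with constants $\kappa\ne0$ and $\beta$. The formula for $\eta$ shows that this map carries the $b_j$ to the $b_j'$, and the formula for $F$ shows that it preserves the $e_j$. The points with $e_j=1$ are $0,s_2,\dots,s_{k-1}$. Letting the $s_l$ vary, we find $\beta=0$ and $\psi_l(s_l)=\kappa s_l$. The points with $e_j<0$ give $a_i'=\kappa a_i$ and $\eps_i'=\eps_i$. \hfill$\Box$

\section{Coincidences between lengths}

We use two counting theorems.

\medskip\noindent
(C1) \emph{Let $Z\subset\R^N$ be definable and let $\epsilon>0$. There is a constant $C$ such that the integer points of $Z$ of size at most $T$ lie on at most $CT^\epsilon$ irreducible real algebraic varieties of degree at most $C$, each having a nonempty open set of smooth real points contained in $Z$.} This is the Pila--Wilkie theorem in the form \cite[Theorem 3.6]{P2}. The varieties are the components of the Zariski closures of the blocks.

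\medskip\noindent
(C2) \emph{An irreducible affine variety of dimension $k$ and degree $D\ge2$ has $O(T^{k-1/2+\epsilon})$ integer points of size at most $T$, with a constant depending only on $D$, $\epsilon$ and the ambient dimension} \cite{P1}.

\medskip
A statement holds for \emph{almost all} $m\in L\cap\cC$ if it has $o(T^k)$ exceptions with $|m|\le T$.

\begin{prop}\label{count}
Let $k\ge2$ and $k'\le k$. For almost all $m\in L\cap\cC$, every closed geodesic of $E'$ of length $h(m)$ has an integral $\Phi'$ such that $(E',\Phi')$ is a rescaling of $(E,\Phi_m)$.
\end{prop}

\begin{pf}
Fix one of the manifolds $\cS$ that Lemma \ref{closed} attaches to $E'$, and write $I'=I_\cS$. Let $Z$ be the set of $(\xi,\xi')\in\cC\times\R^{k'}$ for which $\xi'\cdot I'$ has a critical point $\Phi'\in\cS$, with critical value $h(\xi)$, such that $(E',\Phi')$ is not a rescaling of $(E,\Phi_\xi)$. This set is definable. Every exceptional $m$ with $|m|\le T$ is, for some $\cS$, the first component of an integer point of $Z$ of size $O(T)$. By (C1), it suffices to show that each of the resulting varieties $X$ accounts for $O(T^{k-1/2+\epsilon})$ values of $m$.

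If $X$ does not dominate the first factor, these values lie on a hypersurface of bounded degree, and their number is $O(T^{k-1})$.

Suppose that $X$ dominates the first factor. Choose a smooth open piece $X_0\subset Z$ of $X$ on which both projections have constant rank, and on which a definable choice of $\Phi'$ is $C^1$. Differentiate $h(\xi)=\xi'\cdot I'(\Phi')$ and use that $\Phi'$ is critical. This gives
\begin{equation}\label{forms}
\nabla h(\xi)\cdot d\xi=I'(\Phi')\cdot d\xi'\qquad\text{on }X_0 .
\end{equation}
If the second projection were not an immersion, $X_0$ would locally carry a nonzero semialgebraic vector field $(\zeta,0)$. Along a semialgebraic section of the first projection we would get $\zeta(\xi)\cdot\nabla h(\xi)=0$, contrary to (\ref{dense}). Hence $k\le\dim X\le k'\le k$.

If $X$ is not an affine subspace, (C2) gives the required bound. If it is, then it is the graph of an affine map whose linear part $A$ is invertible, and (\ref{forms}) becomes
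\[
I(\Phi_\xi)={}^t\!A\,I'(\Phi').
\]
The left side has rank $k-1$. So $\dim\cS=k-1$, the map $I'$ is an immersion at $\Phi'$, and locally $\Phi'=\Phi_{\psi(s(\xi))}$ for an analytic diffeomorphism $\psi$. Its complexification satisfies (\ref{rel}). By Proposition \ref{torelli} we have a rescaling, which the definition of $Z$ forbids.
\end{pf}

Call $m\in L\cap\cC$ \emph{good} if all closed geodesics of $E$ of length $h(m)$ lie on the level $\Phi_m$. Taking $E'=E$ we obtain:

\begin{cor}\label{good}
Almost all $m\in L\cap\cC$ are good.
\end{cor}

Call a set $S\subset(0,\infty)$ \emph{adapted} to $E$ if $S\subset\Lsp(E)$ and, in case $k\ge2$, it contains $h(m)$ for every good $m$.

\begin{cor}\label{adapted}
If one set is adapted to both $E$ and $E'$, and these are not both spheres, then they have the same reduced axes.
\end{cor}

\begin{pf}
Say $k\ge k'$. For almost all $m$ the number $h(m)$ lies in $\Lsp(E')$. By Proposition \ref{count} there is a $\kappa$ with $a_i'=\kappa a_i$ and $\eps_i'=\eps_i$, and for almost all $m$ the number $h(m)$ is a period on the rescaled level. Rescaling multiplies the actions by $\sqrt\kappa$ and divides $\nu$ by $\sqrt\kappa$. So almost all $m\in L\cap\cC$ lie in $\sqrt\kappa L$. A proper subgroup of $L$ has density at most $1/2$, so $L\subset\sqrt\kappa L$ and $\kappa\le1$. Now $k=k'$, and exchanging the two ellipsoids gives $\kappa=1$.
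\end{pf}

\section{Proof of Theorem \ref{t1}}

\subsection{The wave trace}

We use two results of Duistermaat and Guillemin \cite{DG} on the distribution $\mathrm{tr}\exp(-it\sqrt\Delta)$.

\medskip\noindent
(T1) Its positive singularities lie in $\Lsp(E)$.

\medskip\noindent
(T2) Let $\varphi_\ell$ be the geodesic flow at time $\ell$. Suppose that its fixed set on the unit cotangent bundle is a manifold of pure dimension $D$ and is \emph{clean}, meaning that its tangent spaces are the fixed spaces of $d\varphi_\ell$. Then the leading singularity at $\ell$ is $(t-\ell-i0)^{-(D+1)/2}$ times a sum over the components of the fixed set. Up to a constant depending on $D$, each component contributes a Maslov phase times its volume for a canonical positive density. This density is the intrinsic density on the fixed space of the symplectic map $d\varphi_\ell$, divided by $|dH|$. The intrinsic density is multiplicative for symplectic direct sums, and for the identity map it is the symplectic volume.

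\begin{lem}\label{trace}
If $m$ is good, the wave trace is singular at $h(m)$. The modulus of its leading coefficient is
\begin{equation}\label{amp}
c\,f(m)\prod_{a_i\ \rm multiple}J_i^{\,n_i-2},
\end{equation}
where $c>0$ is independent of $m$, and $f(m)>0$ depends only on $m$ and the function $H(I)$.
\end{lem}

\begin{pf}
Put $\ell=h(m)$. The fixed set is the level $\Phi_m$. Let $X_1,\dots,X_k$ be the Hamiltonian fields of the actions. By Lemma \ref{regular}(2), along the level
\[
d\varphi_\ell(\zeta)=\zeta+\ell\sum_{i,j}\frac{\partial^2H}{\partial I_i\partial I_j}\,dI_j(\zeta)\,X_i .
\]
By the choice of $\cC$, the Hessian of $H$ is nondegenerate on $\ker dH$. So the fixed set is clean. Its components are permuted transitively by isometries. They therefore contribute equally and do not cancel.

Complete the $X_i$ to a symplectic basis of a $2k$-dimensional subspace of the tangent space. On this subspace the matrices of $d\varphi_\ell$ and $dH$ depend only on $H(I)$ and $m$. On its symplectic complement $d\varphi_\ell$ is the identity and $dI=0$. Hence the canonical density is a number $f(m)$ times Liouville measure divided by $|dI|$. Lemma \ref{regular}(4) gives (\ref{amp}).
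\end{pf}

\subsection{Recovering the axes and their multiplicities}\label{mult}

Let $E$ and $E'$ be isospectral. If both are spheres, Weyl's law gives the dimension and the radius. Otherwise consider the positive singular support of their common wave trace. It is adapted to both, by (T1) and Lemma \ref{trace}. By Corollary \ref{adapted} the reduced axes agree.

The space $\fB$, the regular values and the function $H(I)$ depend only on the reduced axes. So we may use one cone $\cC$ for both ellipsoids. Comparing (\ref{amp}) for the two, we find that $\prod J_i^{\,n_i-n_i'}$ takes one and the same value at $\Phi_m$ for almost all $m$. The directions of these $m$ are dense in $\cC$, so the product is constant on an open set of parameters $s$. By (\ref{cauchy}), $n_i=n_i'$ for all $i$. This proves Theorem \ref{t1}. \hfill$\Box$

\section{Solid ellipsoids and length spectra}

We recover the closed geodesics of $E$ as limits of billiard trajectories. We need the following standard facts about a smooth strictly convex domain, with Dirichlet or Neumann conditions \cite{AM,GM}.

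\medskip\noindent
(B1) The positive singularities of the wave trace are lengths of periodic billiard trajectories or belong to $\Lsp(E)$.

\medskip\noindent
(B2) A sequence of periodic billiard trajectories whose lengths tend to $\ell>0$, and whose numbers of reflections tend to infinity, has a subsequence converging in phase space to a closed geodesic of length $\ell$.

\medskip\noindent
(B3) At a length outside $\Lsp(E)$ whose periodic billiard trajectories form a clean set, (T2) holds for the billiard flow. In the Dirichlet case the phase includes a factor $-1$ for each reflection.

\medskip
For ellipses, (B3) is used in this form in \cite{HZ2}. For an ellipsoid, the periodic trajectories with a given number of reflections have finitely many lengths, since these are critical values of a semialgebraic function. So by (B2), every positive accumulation point of the billiard lengths lies in the closed set $\Lsp(E)$.

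\begin{lem}\label{billiard}
Let $k\ge2$ and let $m$ be good. There are billiard lengths $\ell_N$, increasing strictly to $h(m)$, at which the wave trace of $\Omega$ is singular. The modulus of the leading coefficient at $\ell_N$ has the form (\ref{amp}). Here $c$ is independent of $m$ and $N$, the factor $f$ depends only on $m$, $N$ and the reduced axes, and the $J_i$ are evaluated on a level that tends to $\Phi_m$.
\end{lem}

\begin{pf}
Near $\Phi_m$, the elements of $\widehat\fB$ with $e=1$ are obtained from (\ref{phi}) by replacing the factor $\lambda$ with $\lambda-s_0$. At a reflection $\Phi(0)=V(0)^2>0$, so billiard trajectories have $s_0>0$. Their coordinate $\lambda_0$ oscillates in $[0,s_0]$, once for each reflection.

Glue incoming to outgoing vectors along the boundary. The proof of Lemma \ref{regular} then applies with one more circle. The lattice is $\Z\oplus L$, and the additional action is
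\[
I_0=\int_0^{s_0}\sqrt\Phi\,d\lambda=s_0^{3/2}g(s_0,s),
\]
with $g$ analytic and positive. The other actions $I(s_0,s)$ are analytic across $s_0=0$. A level consists of periodic trajectories with winding vector $(N,m)$ exactly when it is a critical point of $NI_0+m\cdot I$, and the length is the critical value.

Apply (\ref{res}) to $\Psi=\partial\Phi/\partial s_0$ at $\Phi_m$. Here $e(\Psi)=0$ and $\Psi(0)>0$. Integration over a closed geodesic of length $h(m)$ gives
\[
2\,\partial_{s_0}(m\cdot I)=-\Psi(0)\oint\frac{dt}{U_\lambda(0)}<0 .
\]
Put $s_0=\tau w^2$ with $\tau=N^{-2}$ and $w>0$. The critical point equations become
\begin{equation}\label{ift}
\partial_s(m\cdot I)+\tau w^3\partial_sg=0,\qquad
\partial_{s_0}(m\cdot I)+w\big(\tfrac32g+\tau w^2\partial_{s_0}g\big)=0 .
\end{equation}
At $\tau=0$ they have a solution with $s=s(m)$ and $w=w_0>0$. It is nondegenerate, by the choice of $\cC$. For large $N$ there is thus a unique nearby solution, which is a nondegenerate critical point. Its critical value is
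\[
\ell_N=h(m)-\tfrac12\,g(0,s(m))\,w_0^3N^{-2}+O(N^{-4}),
\]
and this is strictly increasing for large $N$.

We claim that for large $N$ no other level carries a trajectory of length $\ell_N$. First consider closed geodesics. Those of length near $h(m)$ lie near the level $\Phi_m$, because $m$ is good. Their lengths are values of $h$ on a bounded part of $L$, so $\ell_N\notin\Lsp(E)$ for large $N$.

Now take billiard trajectories of lengths $\ell_N$, for a sequence of $N$ tending to infinity. Their numbers of reflections $\tilde N$ tend to infinity. By (B2) and the goodness of $m$, their integrals tend to $\Phi_m$. Their remaining winding vectors $\tilde m$ are bounded, as all the actions and winding numbers are positive, so we may assume $\tilde m$ constant. The second equation of (\ref{ift}), written for $(\tilde N,\tilde m)$, shows that $w$ converges. The first then shows that $\tilde m$ is proportional to $m$, and the lengths give $\tilde m\cdot I(\Phi_m)=h(m)$. So $\tilde m=m$. By uniqueness our trajectories have length $\ell_{\tilde N}$. Hence $\tilde N=N$, which proves the claim.

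The proof of Lemma \ref{trace} now applies, with (B3) in place of (T2).
\end{pf}

\noindent{\bf Proof of Theorem \ref{t2}.}
Weyl's law gives the dimension and the volume. This settles intervals and the case of two balls. Plane ellipses are determined by their area and perimeter. In the remaining cases, consider the positive accumulation points of the singular support of the wave trace. By (B1), (B2) and Lemma \ref{billiard}, this set is adapted to both $E$ and $E'$. So the reduced axes agree, by Corollary \ref{adapted}. Compare the leading coefficients at $\ell_N$ and let $N\to\infty$. We find that $\prod J_i^{\,n_i-n_i'}$ has the same value at $\Phi_m$ for almost all $m$. As in Section \ref{mult}, $n_i=n_i'$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{t3}.}
Along a geodesic or a billiard trajectory, each $x_i$ stays in the span of the initial $x_i$ and $y_i$. So (3) implies (1) and (2). For two spheres, the shortest length of either kind gives the radius. Otherwise we apply Corollary \ref{adapted}. Under (1) we apply it to $\Lsp(E)$. Under (2) we apply it to the set of positive accumulation points of the billiard lengths, which is adapted by (B2) and Lemma \ref{billiard}. \hfill$\Box$

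\appendix
\section{Appendix: An Ax--Schanuel inequality}

The following is a special case of a theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}, and the proof follows theirs.

\begin{prop}\label{ax}
Let $dF=MF$ be an integrable algebraic linear system with regular singularities on a smooth irreducible variety $Y$, with fundamental matrix $F$. Suppose that the Zariski closure $G$ of its monodromy is connected and that the radical of $G$ is unipotent. Let $\Gamma$ be a small connected complex submanifold that is Zariski dense in $Y$. Let $X$ be the Zariski closure of $\{(y,F(y)):y\in\Gamma\}$. Then $X$ lies in the $G$-torsor $P=\{(y,F(y)\gamma):y\in Y,\ \gamma\in G\}$, and
\[
\dim X\ge\dim\Gamma+\dim G .
\]
\end{prop}

\begin{pf}
By Schlesinger's density theorem $P$ is algebraic, so it contains $X$. On $P$ write $Z=F\gamma$. The function $\gamma$ is multivalued, but the form $\theta=\gamma^{-1}d\gamma=Z^{-1}(dZ-MZ)$ is algebraic. It takes values in the Lie algebra $\mathfrak g$ of $G$.

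Restrict to a smooth open subset of $X$ on which $\theta$ has constant rank, and shrink $\Gamma$ accordingly. The subspace $\theta(T_pX)\subset\mathfrak g$ depends algebraically on $p$ and is locally constant along the fibres of $\gamma$. The graph over $\Gamma$ lies in one fibre and is Zariski dense in $X$. So this subspace is a constant $\mathfrak h$. By the Maurer--Cartan equation, $\mathfrak h$ is a Lie subalgebra.

Let $K$ be the smallest algebraic subgroup of $G$ whose Lie algebra contains $\mathfrak h$. The coset $\gamma K$ is locally constant on $X$. So the image of $X$ in $P/K$ is tangent to the horizontal leaves. It dominates $Y$, and is therefore generically finite over $Y$. Thus the monodromy has a finite orbit in $G/K$, and $K=G$.

It follows that $\mathfrak h\supset[\mathfrak h,\mathfrak h]=[\mathfrak g,\mathfrak g]$. Since $G/[G,G]$ is a vector group, $\mathfrak h$ is algebraic, and so $\mathfrak h=\mathfrak g$. Hence $\theta$ has rank $\dim G$ on $X$, while its kernel contains the tangent spaces of the graph over $\Gamma$.
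\end{pf}

\end{document}
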